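\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Bk}{\mathrm{Bk}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\dlog}{\mathrm{dlog}\,}
\numberwithin{equation}{section}

\begin{document}
\title{The Bogomolov bound in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
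We prove that the Bogomolov bound for the singularities of a log terminal
surface of Picard number one holds in every characteristic $p>0$, provided
that each point is weighted by the order of its prime-to-$p$ local
fundamental group. Nothing is assumed about the canonical class or about
liftings to characteristic zero. It follows that a rational homology
projective plane with tame quotient singularities has at most five singular
points. We deduce the bound from a structure theorem for normal surfaces with
negative orbifold Euler characteristic, which also describes the affine
surfaces with negative Euler characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a projective surface of Picard number one with log terminal (klt)
singularities over an algebraically closed field $k$. If $k=\C$, then the germ
of $X$ at a point $x$ is a quotient $\C^2/G_x$, with $G_x$ a finite group
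without pseudo-reflections, and
\begin{equation}\label{eq-classical}
\sum_{x\in X}\Bigl(1-\frac{1}{|G_x|}\Bigr)\leq \chi(X),
\end{equation}
where $\chi$ is the topological Euler characteristic. This is the
\emph{Bogomolov bound}. It follows from the orbifold Bogomolov--Miyaoka--Yau
inequality if $K_X$ is nef \cite{miyaoka,megyesi}, and it is due to Keel and
McKernan if $-K_X$ is nef \cite[\S9]{km}. It is a basic tool in the study of
log del Pezzo surfaces \cite{km,belousov} and of rational homology projective
planes \cite{kollar-bmy,hk}.

Assume from now on that $k$ has characteristic $p>0$. The number $|G_x|$ can
still be read off from the resolution graph of $x$, but \eqref{eq-classical}
is false for every $p$ (see Section \ref{subsec-counter}). This raises the
problem of finding out what remains of the bound and, in particular, whether
it holds when all the singularities are tame. The known results rely on
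classification or on lifting. Lacini's classification settles the case where
$-K_X$ is ample and $p>5$ \cite{lacini}, and Langer proved logarithmic
Bogomolov--Miyaoka--Yau inequalities for pairs that lift modulo $p^2$
\cite{langer}. As far as we know, no general bound was available for ample
$K_X$ in any positive characteristic, even for tame quotient singularities.

We show that the wild part of the singularities is the only obstruction. Denote
by $r(x)$ the order of the maximal prime-to-$p$ quotient of the local \'etale
fundamental group at $x$. In Section \ref{sec-bound}, we prove that
\begin{equation}\label{eq-main}
\sum_{x\in X}\Bigl(1-\frac{1}{r(x)}\Bigr)\leq \chi(X)
\end{equation}
for every projective klt surface $X$ of Picard number one and for every $p$
(Theorem \ref{thm-bound}). For tame quotient singularities, this is exactly
\eqref{eq-classical}. As a consequence, a rational homology projective plane
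with tame quotient singularities has at most five singular points (Corollary
\ref{cor-five}), as it does over $\C$. The stronger complex inequality that
involves $K_X^2$ does not extend in the same way.

The bound \eqref{eq-main} is deduced from a structure theorem that we prove in
Section \ref{sec-negative}. Let $U$ be a normal surface that is either affine,
or projective and $\Q$-factorial of Picard number one. If $U$ violates
\eqref{eq-main}, then some purely inseparable quotient of $U$ contains a
cylinder over a curve (Theorem \ref{thm-cylinder}). As a second application, we
find that a normal affine surface with negative Euler characteristic is fibered
over a hyperbolic curve, with general fiber homeomorphic to $\A^1$ (Corollary
\ref{cor-affine}). For complex open surfaces, see \cite{gp}. Smooth projective
surfaces with negative Euler characteristic in characteristic $p$ were shown to
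be uniruled by Shepherd-Barron \cite{sb-geography}.

Like \cite{sb-geography}, our proof uses the instability of the cotangent
bundle to produce a foliation, and divides by this foliation as in
\cite{rs,ekedahl}. This is carried out in Section \ref{sec-quotient}. The
quotient can have very bad singularities. However, both sides of
\eqref{eq-main} are unchanged, and we show in Section \ref{sec-euler} that the
failure of \eqref{eq-main} also survives the minimal model program. The
construction can therefore be repeated. It first drives the log canonical
volume to zero, and then it makes the anticanonical volume grow until the
surface is forced to contain a cylinder.

\subsection*{Notations}
We fix an algebraically closed field $k$ of characteristic $p>0$ and a prime
$\ell\neq p$. A surface is an integral quasi-projective $k$-scheme of dimension
two, and points are closed. We denote by $\chi(S)$ the $\ell$-adic Euler
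characteristic with proper supports of a $k$-variety $S$, and by $\Fr$ the
absolute Frobenius morphism. A \emph{cylinder} in a surface is a non-empty open
subscheme isomorphic to $C\times\A^1$, with $C$ a smooth curve.

A \emph{radicial quotient} of a normal surface $U$ is a finite, dominant,
purely inseparable $k$-morphism $U\to U'$ to a normal surface. Every subfield
$L\supset k$ of $k(U)$ over which $k(U)$ is finite and purely inseparable
determines such a quotient, with structure sheaf $\cO_U\cap L$. It is a
universal homeomorphism, and a power of $\Fr$ factors through it.

In a \emph{pair} $(Z,B)$, the surface $Z$ is normal and projective and $B$ is a
reduced divisor, possibly zero. We call it an $snc$-pair if $Z$ is smooth and
$B$ has strict normal crossings. The terms klt, plt and dlt are used as in
\cite{kollar}.

\section{The tame orbifold Euler characteristic}\label{sec-euler}
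\subsection{Local fundamental groups}\label{subsec-local}
We will use the following facts on surface singularities. They hold in all
characteristics; see \cite[\S3.3 and \S4.1]{kollar}, and \cite{brieskorn} for
the graphs of complex quotient singularities.

\begin{enumerate}
\item[(F1)] A klt point $x$ is a rational singularity, and hence
$\Q$-factorial. The exceptional locus of its minimal resolution is a tree of
smooth rational curves with strict normal crossings. The weighted dual graph is
that of a complex singularity $\C^2/G$, with $G$ finite and without
pseudo-reflections. We put $n(x)=|G|$.

\item[(F2)] If $(Z,C)$ is plt at a point $z$ of $C$, then $C$ is smooth at $z$.
If $Z$ is singular at $z$, the exceptional locus of the minimal resolution is a
chain $T_1,\ldots,T_m$. The strict transform of $C$ meets it transversally in a
single point, which lies on $T_m$, and the coefficient of $T_1$ in the pullback
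of $C$ is $1/n(z)$.

\item[(F3)] If $(Z,B)$ is a dlt pair, then $Z$ is klt, $B$ has strict normal
crossings on the smooth locus of $Z$, and $(Z,B)$ is plt at every singular
point of $Z$.

\item[(F4)] Let $(Z,B)$ be a $\Q$-factorial pair, and let $C\not\subset B$ be an
irreducible curve with normalization $C^\nu$. There is an effective
$\Q$-divisor $\sum d_c\,c$ on $C^\nu$, the different, such that
$$(K_Z+B+C)\cdot C=\deg K_{C^\nu}+\sum d_c.$$
If $d_c<1$, then the image $z$ of $c$ does not lie on $B$, the pair $(Z,C)$ is
plt at $z$, and $d_c=1-1/n(z)$.
\end{enumerate}

\begin{definition}
Let $U$ be a normal surface. For every point $x$ of $U$, we denote by
$r(x)\in\Z_{>0}\cup\{\infty\}$ the order of the maximal prime-to-$p$ quotient
of the \'etale fundamental group of the punctured spectrum of
$\widehat{\cO}_{U,x}$. The tame orbifold Euler characteristic of a locally
closed subset $S$ of $U$ is
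$$\chi^t(S)=\chi(S)-\sum_{x\in S}\Bigl(1-\frac{1}{r(x)}\Bigr),$$
where $1/\infty=0$.
\end{definition}

By purity of the branch locus, $r(x)=1$ at smooth points, so that the sum is
finite. The function $\chi^t$ is additive with respect to finite partitions,
it is non-negative on finite sets, and $\chi^t\leq\chi$. By the topological
invariance of the \'etale site, $r$ and $\chi^t$ do not change when we pass to a
radicial quotient.

\begin{lemma}\label{lemm-divides}
If $x$ is a klt point, then $r(x)$ divides $n(x)$.
\end{lemma}
\begin{proof}
If a normal surface singularity is resolved by a tree of smooth rational curves
with strict normal crossings, then its prime-to-$p$ local fundamental group is
the prime-to-$p$ completion of the group that Mumford's presentation attaches
to the weighted dual graph \cite[Theorem 3]{cs}; see also \cite{gm}. In our
case, the latter group is the group $G$ in (F1).
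\end{proof}

\begin{lemma}\label{lemm-curve}
Let $(Z,B)$ be a $\Q$-factorial pair, and let $C\not\subset B$ be an
irreducible curve such that $(K_Z+B+C)\cdot C<0$.
\begin{enumerate}
\item We have $\chi^t(C\setminus B)>0$.
\item If $C$ meets $B$, then $C\setminus B\cong\A^1$, the pair $(Z,C)$ is plt
along $C\setminus B$, and $C\setminus B$ contains at most one singular point of
$Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (F4), we have $C^\nu\cong\Pro^1$ and $\sum d_c<2$. Let $C^o$ be the set of
points $c$ of $C^\nu$ with $d_c<1$. By (F2) and (F4), it maps isomorphically
onto an open subset of $C\setminus B$ with finite complement. Using Lemma
\ref{lemm-divides}, we find
$$\chi^t(C\setminus B)\geq\chi^t(C^o)\geq 2-\sum d_c>0.$$
If $C$ meets $B$, then one of the coefficients $d_c$ is at least one, so that
the sum of the others is less than one. Each of these is either zero or at
least $1/2$, according to whether $Z$ is smooth or singular at the image of
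$c$. This proves (2).
\end{proof}

\subsection{Models}\label{subsec-models}
\begin{definition}
A normal surface $U$ is called admissible if it is affine, or if it is
projective and $\Q$-factorial of Picard number one. A model of $U$ is an
$snc$-pair $(Y,D)$ together with an isomorphism
$Y\setminus D\cong U\setminus\Sigma$, for some finite subset $\Sigma$ of $U$.
\end{definition}

Models exist, by resolution of singularities. A radicial quotient of an
admissible surface is admissible. The complement of a closed curve in an
admissible surface is affine: in the projective case every curve is ample, and
in the affine case this is a theorem of Nagata \cite{nagata}.

Let us describe the boundary of a model $(Y,D)$ of an admissible surface $U$.
If $U$ is projective, we put $X=U$. If $U$ is affine, we choose a normal
projective compactification $X$ such that $X\setminus U$ is the support of an
ample divisor; in particular, $X\setminus U$ is connected. We can dominate $X$
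and $Y$ by a smooth projective surface without changing $U\setminus\Sigma$. By
Zariski's connectedness theorem, the connected components of $D$ then correspond
to those of $\Sigma\cup(X\setminus U)$. We denote them by $D_x$, $x\in\Sigma$,
and $D_\infty$, where $D_\infty=\emptyset$ if $U$ is projective. We obtain a
proper birational morphism
$$h:Y\setminus D_\infty\to U$$
with $h^{-1}(x)=D_x$ for $x\in\Sigma$. If $U$ is affine, then $D_\infty$
supports a nef and big divisor, and it meets every curve on $Y$ that is not
contained in $D$.

\subsection{Extremal contractions}
Let $(Y,D)$ be an $snc$-pair. By a \emph{contraction sequence}
$f:(Y,D)\to(Z,B)$ we mean a composition
$$(Y,D)=(Z_0,B_0)\to(Z_1,B_1)\to\ldots\to(Z_m,B_m)=(Z,B)$$
where $Z_j\to Z_{j+1}$ is the birational contraction of a
$(K_{Z_j}+B_j)$-negative extremal curve and $B_{j+1}$ is the pushforward of
$B_j$. All these pairs are dlt, and $K_Y+D-f^*(K_Z+B)$ is effective. We refer
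to \cite{tanaka} for the cone and contraction theorems for surfaces in
characteristic $p$. If $K_Y+D$ is pseudo-effective, they yield a contraction
sequence such that $K_Z+B$ is nef. In the opposite case, we will use the
following form of the minimal model program.

\begin{lemma}\label{lemm-mmp}
Let $A$ be a nef $\Q$-divisor on $Y$ such that $K_Y+D+A$ is not
pseudo-effective. There is a contraction sequence $f:(Y,D)\to(Z,B)$ with one of
the following properties:
\begin{enumerate}
\item the surface $Z$ is fibered over a curve, and a general fiber
$R\cong\Pro^1$ satisfies $(B+f_*A)\cdot R<2$;
\item the surface $Z$ has Picard number one, $-(K_Z+B)$ is ample, and
$(K_Z+B)^2>A^2$.
\end{enumerate}
In case (1), the surface $Z\setminus B$ contains a cylinder.
\end{lemma}
\begin{proof}
Since $A$ is nef and $K_Y+D+A$ is not, the cone theorem provides an extremal
ray on which both $K_Y+D$ and $K_Y+D+A$ are negative. Suppose that its
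contraction is birational. The pushforward of $A$ is nef, with
self-intersection at least $A^2$. The divisor $K_Y+D+A$ is the sum of the
pullback of its pushforward and an effective divisor, so that this pushforward
is not pseudo-effective. Hence, we can continue until we reach a contraction
onto a curve or a point. The first case gives (1). In the second case,
$-(K_Z+B)-f_*A$ is ample, which gives (2).

In case (1) we have $B\cdot R\leq 1$. By Tsen's theorem, the generic fiber of
$Z\setminus B$ is a projective or an affine line, and the last assertion
follows.
\end{proof}

The next proposition is a variant of the behaviour of the Euler characteristic
in the theory of almost minimal models; see \cite{miyanishi}. It is the reason
for the admissibility condition.

\begin{prop}\label{prop-monotone}
Let $(Y,D)$ be a model of an admissible surface $U$, and let
$f:(Y,D)\to(Z,B)$ be a contraction sequence. There exists an admissible open
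subset $U^\flat$ of $U$ such that $Z\setminus B$ is isomorphic to the
complement of a finite set in $U^\flat$, and
$$\chi^t(Z\setminus B)\leq\chi^t(U^\flat)\leq\chi^t(U).$$
\end{prop}
\begin{proof}
Let $z$ be a point of $Z\setminus B$. An irreducible component of $D$ that
meets $f^{-1}(z)$ must be contracted to $z$. Hence, $f^{-1}(z)$ contains every
connected component of $D$ that it meets. The curves in $f^{-1}(z)$ have a
negative definite intersection matrix, so that $f^{-1}(z)$ is disjoint from
$D_\infty$.

We claim that $f^{-1}(z)$ contains no curve $C\not\subset D$. If $U$ is affine,
such a curve would meet $D_\infty$. If $U$ is projective, then $f^{-1}(z)$ would
contain the support of the pullback of the ample curve $h(C)$, contradicting
negative definiteness. Thus $f^{-1}(z)$ is either a point of $Y\setminus D$ or
one of the divisors $D_x$. In other words, it is a fiber of $h$. Since $Z$ and
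$U$ are normal, this identifies $Z\setminus B$ with an open subset $W$ of $U$.

Let $\Gamma$ be the union of the closed curves in $U$ whose strict transforms
on $Y$ are contracted by $f$, and put $U^\flat=U\setminus\Gamma$. This surface
is admissible. Our claim shows that $W\cap\Gamma=\emptyset$. Every irreducible
curve in $U$ that is not contained in $\Gamma$ meets $W$, so that
$U^\flat\setminus W$ is finite and $\chi^t(W)\leq\chi^t(U^\flat)$.

It remains to show that $\chi^t(\Gamma)\geq0$. The above arguments apply to each
intermediate pair $(Z_j,B_j)$, and identify $Z_j\setminus B_j$ with an open
subset $W_j$ of $U$. Consider the indices $j$ such that the curve $C_j$
contracted by $Z_j\to Z_{j+1}$ is not contained in $B_j$. Since $W_j$ is disjoint
from the curves contracted at the earlier steps, the sets $C_j\cap W_j$ are
pairwise disjoint. They cover $\Gamma$ up to a finite set. We have
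$(K_{Z_j}+B_j)\cdot C_j<0$ and $C_j^2<0$, so that $\chi^t(C_j\cap W_j)>0$ by
Lemma \ref{lemm-curve}. The result follows by additivity.
\end{proof}

\section{Construction of radicial quotients}\label{sec-quotient}
Throughout this section, $(Z,B)$ is a dlt pair. We put
$$W=Z\setminus B,\qquad M=K_Z+B.$$
A $\Q$-divisor on $Z$ and its pullback to a resolution are denoted by the same
symbol.

\subsection{Twigs}
A \emph{twig} of an $snc$-pair $(Y,D)$ is a chain $T=T_1+\ldots+T_m$ of rational
components of $D$, with $T_i^2\leq-2$ for all $i$, that meets $D-T$ in exactly
one point, this point lying on $T_m$. The degree of $K_Y+D$ is $-1$ on $T_1$ and
zero on the other components. The \emph{bark} of $T$ is the $\Q$-divisor
supported on $T$ that has these same degrees. It is effective, because the
intersection matrix of $T$ is negative definite.

\begin{lemma}\label{lemm-twig}
The bundle $\Omega^1_Y(\log D)$ has a nowhere vanishing section on a
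neighbourhood of any twig $T$.
\end{lemma}
\begin{proof}
Let $T_{m+1}$ be the component of $D-T$ that meets $T$. Define integers $u_i$ by
$$u_0=0,\qquad u_1=1,\qquad u_{i+1}=-(T_i^2)u_i-u_{i-1}\quad(1\leq i\leq m).$$
Consecutive terms are coprime, and $\Theta=\sum_{i=1}^{m+1}u_iT_i$ has degree
zero on $T_1,\ldots,T_m$. Since $T$ contracts to a rational singularity, $\Theta$
is the divisor of a function $\theta$ on a neighbourhood of $T$
\cite[12.1]{lipman}. We show that $\dlog\theta$ vanishes nowhere on $T$. For
$1\leq i\leq m$, consider the residue sequence
$$0\to\Omega^1_{T_i}(\log(D-T_i)|_{T_i})\to\Omega^1_Y(\log D)|_{T_i}
\to\cO_{T_i}\to0.$$
The residue of $\dlog\theta$ is the constant $u_i$, so that we are done if
$p\nmid u_i$. If $p\mid u_i$, then $i>1$, and $\dlog\theta$ restricts to a
section of the line bundle on the left, which has degree zero. This section is
non-zero, because its residue at $T_{i-1}\cap T_i$ is $u_{i-1}$. Hence, it has
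no zeros.
\end{proof}

\begin{lemma}\label{lemm-resolution}
There exist a resolution $g:Y\to Z$, which is an isomorphism over the smooth
locus, and an effective $g$-exceptional $\Q$-divisor $\Bk$, with the following
properties. The reduced inverse image $D$ of $B\cup\Sing(Z)$ has strict normal
crossings, $\Bk$ is supported on a disjoint union of twigs of $(Y,D)$, and
$$(K_Y+D-\Bk)^2-4c_2(\Omega^1_Y(\log D))\geq M^2-4\chi^t(W).$$
\end{lemma}
\begin{proof}
Over the singular points of $Z$ that lie on $B$, we take the minimal resolution.
By (F2) and (F3), each exceptional fiber is a twig.

Let $x$ be a singular point of $W$, and let $\C^2/G$ be as in (F1). Let $Q$ be the
quotient by $G$ of the blow-up of $\C^2$ at the origin, and let $E_Q\subset Q$ be
the image of the exceptional curve $E$. The pair $(Q,E_Q)$ is plt. On the minimal
resolution of $Q$, the fiber over the origin of $\C^2/G$ therefore consists of a
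central curve with twigs attached to it. If $G$ is not cyclic, this is the minimal
resolution of $\C^2/G$ \cite{brieskorn}. If $G$ is cyclic, it is a toric
resolution. The ray of $E_Q$ is the diagonal, which lies in the cone spanned by the
exceptional rays of the minimal resolution of $\C^2/G$. Thus our resolution is
obtained from the minimal one by repeatedly blowing up nodes of the exceptional
divisor. In both cases, $x$ has a resolution with the same weighted dual graph, and
this is the one that we take.

Let $\Bk$ be the sum of the barks of all these twigs. The divisor $K_Y+D-\Bk-M$ is
exceptional, and it has degree zero on every component of the twigs. Hence, it is
of the form $\sum_x A_x$, where $x$ runs through $\Sing(W)$ and $A_x$ is supported
over $x$. The number $A_x^2$ only depends on the weighted graph, so that we can
compute it over $\C$. There, $A_x$ is the pullback of
$K_{Q/(\C^2/G)}+E_Q$. The pullback of the latter divisor to the blow-up of $\C^2$
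is $2E$, so that $A_x^2=-4/n(x)$. It follows that
$$(K_Y+D-\Bk)^2=M^2-4\sum_{x\in\Sing(W)}\frac{1}{n(x)}.$$
On the other hand, $c_2(\Omega^1_Y(\log D))=\chi(Y\setminus D)$, by the equality
$c_2(Y)=\chi(Y)$ and the residue sequence. Since
$Y\setminus D=W\setminus\Sing(W)$, the result follows from Lemma
\ref{lemm-divides}.
\end{proof}

\subsection{Instability of the logarithmic cotangent bundle}
We fix $(Y,D)$ and $\Bk$ as in Lemma \ref{lemm-resolution}, and we put
$\cE=\Omega^1_Y(\log D)$. We assume for the rest of this section that $H$ is a nef
and big $\Q$-divisor on $Z$ such that
\begin{equation}\label{eq-hyp}
(M^2-4\chi^t(W))\,H^2>(M\cdot H)^2,
\end{equation}
and we denote by $s$ the positive square root of the left hand side. Thus
$s>|M\cdot H|$.

Recall Bogomolov's instability theorem in characteristic $p$
\cite[Theorem 1]{sb-unstable}. Let $\cV$ be a bundle of rank two on a smooth
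projective surface such that $\Delta(\cV)=c_1(\cV)^2-4c_2(\cV)$ is positive. Then,
for some $e\geq0$, the bundle $(\Fr^e)^*\cV$ has an invertible subsheaf $\cO(A)$
such that $\delta=2A-p^ec_1(\cV)$ is big and $\delta^2\geq p^{2e}\Delta(\cV)$.

We apply this theorem after removing the barks from $\cE$ by an elementary
transformation. Transformations of this kind were used by Miyaoka on ramified
covers \cite{miyaoka-orbi}; here the Frobenius morphism takes the place of the
cover.

\begin{prop}\label{prop-unstable}
There is a saturated invertible subsheaf $\cO(N)$ of $\cE$ such that
$$2N\cdot H\geq M\cdot H+s.$$
\end{prop}
\begin{proof}
The degrees $N\cdot H$ of divisors $N$ lie in a discrete subgroup of $\Q$, and
saturation does not lower the degree. Hence, it is enough to find, for every real
number $s'$ with $|M\cdot H|<s'<s$, an invertible subsheaf $\cO(N)$ of $\cE$ with
$2N\cdot H\geq M\cdot H+s'$.

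By Lemma \ref{lemm-twig}, there is a surjection $\cE\to\cO(K_Y+D)$ on a
neighbourhood of the support of $\Bk$. Let $q=p^a$, and put $L=q(K_Y+D)$ and
$J=\lfloor q\Bk\rfloor$. The kernel $\cV$ of the induced surjection
$$(\Fr^a)^*\cE\to\cO(L)|_J$$
is locally free. Its total Chern class is
$$(1+L+q^2c_2(\cE))\,\frac{1+L-J}{1+L}=1+(L-J)+q^2c_2(\cE).$$
As $q$ tends to infinity, $\Delta(\cV)/q^2$ converges to
$(K_Y+D-\Bk)^2-4c_2(\cE)$. By Lemma \ref{lemm-resolution}, we can choose $q$ such
that $\Delta(\cV)H^2\geq(qs')^2$. Let $e$, $A$ and $\delta$ be as in the instability
theorem. The Hodge index theorem gives $\delta\cdot H\geq p^eqs'$. Since $H$ is
pulled back from $Z$, we have $c_1(\cV)\cdot H=qM\cdot H$. Thus, for $n=a+e$, we
have found an invertible subsheaf $\cO(A)$ of $(\Fr^n)^*\cE$ such that
\begin{equation}\label{eq-level}
2A\cdot H\geq p^n(M\cdot H+s').
\end{equation}

Now take the smallest $n\geq0$ for which such a subsheaf exists. We may assume that
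it is saturated, and we must show that $n=0$. Suppose that $n>0$. By minimality and
Cartier descent, $\cO(A)$ is not preserved by the canonical connection on
$\Fr^*(\Fr^{n-1})^*\cE$. The connection therefore induces a non-zero
$\cO_Y$-linear map
$$\cO(A)\to\cO(p^n(K_Y+D)-A)\otimes\Omega^1_Y.$$
It follows that $N=2A-p^n(K_Y+D)$ defines an invertible subsheaf of
$\Omega^1_Y\subset\cE$. By \eqref{eq-level}, we have
$2N\cdot H\geq2p^ns'>M\cdot H+s'$. This contradicts the minimality of $n$.
\end{proof}

\subsection{The quotient by the foliation}
\begin{prop}\label{prop-quotient}
Assume that $W$ is the complement of a finite set in an admissible surface $U$, and
that \eqref{eq-hyp} holds. There exist a radicial quotient $U\to U'$ of degree $p$,
a model $(Y',D')$ of $U'$ and a nef $\Q$-divisor $H'$ on $Y'$ such that
$p(H')^2=H^2$ and
$$p\,(K_{Y'}+D')\cdot H'\leq pM\cdot H-\frac{p-1}{2}(M\cdot H+s).$$
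In particular, the left hand side is less than both $M\cdot H$ and $pM\cdot H$, and
it is negative if $s>3M\cdot H$.
\end{prop}
\begin{proof}
Let $N$ be as in Proposition \ref{prop-unstable}. Then
$N\cdot H>\max\{0,M\cdot H\}$. The annihilator $\cF^{\log}\subset T_Y(-\log D)$ of
$\cO(N)$ is isomorphic to $\cO(N-K_Y-D)$, and the quotient
$T_Y(-\log D)/\cF^{\log}$ embeds into $\cO(-N)$. The $p$-th power of a logarithmic
vector field is logarithmic, so that taking $p$-th powers defines an $\cO_Y$-linear
map
$$\Fr^*\cF^{\log}\to T_Y(-\log D)/\cF^{\log}.$$
If this map were non-zero, the class $p(K_Y+D-N)-N$ would be effective. This is
impossible, because its intersection with $H$ is negative. Hence, the saturation
$\cF$ of $\cF^{\log}$ in $T_Y$ is closed under $p$-th powers. By \cite{rs,ekedahl},
it defines a radicial quotient $\pi:Y\to Y_1$ of degree $p$, and
$$\pi^*K_{Y_1}=K_Y-(p-1)c_1(\cF).$$
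Moreover, if $C$ is a prime divisor on $Y$ with reduced image $C_1$, then
$\pi^*C_1$ equals $C$ if $\cF$ is generically tangent to $C$, and $pC$ otherwise.
Let $D_1$ be the reduced image of $D$, and let $D^{\mathrm{tr}}$ be the sum of the
components of $D$ of the second kind. Then $\cF^{\log}=\cF(-D^{\mathrm{tr}})$, so
that
\begin{equation}\label{eq-canonical}
\pi^*(K_{Y_1}+D_1)=K_Y+D-(p-1)c_1(\cF^{\log})=p(K_Y+D)-(p-1)N.
\end{equation}

Let $U'$ be the radicial quotient of $U$ with function field $k(Y_1)$. We choose a
resolution $Y'\to Y_1$ that is an isomorphism outside $D_1\cup\Sing(Y_1)$, and such
that the reduced inverse image $D'$ of this set has strict normal crossings. Then
$(Y',D')$ is a model of $U'$. Since $\Fr$ factors through $\pi$, there is a nef
$\Q$-Cartier divisor $H_1$ on $Y_1$ with $\pi^*H_1=H$. Let $H'$ be its pullback to
$Y'$. The projection formula and \eqref{eq-canonical} give $p(H')^2=H^2$ and
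$$p\,(K_{Y'}+D')\cdot H'=pM\cdot H-(p-1)N\cdot H.$$
This proves the inequality. Its right hand side is less than $pM\cdot H$, and it can
also be written as $M\cdot H-\frac{p-1}{2}(s-M\cdot H)$. The remaining assertions
follow.
\end{proof}

\section{Surfaces with negative Euler characteristic}\label{sec-negative}
\subsection{A numerical criterion for the existence of a cylinder}
Let $(Y,D)$ be an $snc$-pair. A \emph{test divisor} is a nef and big $\Q$-divisor
$H$ on $Y$ such that $(K_Y+D)\cdot H<0$. Test divisors exist if and only if $K_Y+D$
is not pseudo-effective. We define the \emph{weight} of a test divisor by
$$w(H)=\frac{((K_Y+D)\cdot H)^2}{H^2}.$$

\begin{lemma}\label{lemm-nine}
If $(Y,D)$ has a test divisor $H$ with $w(H)>9$, then $Y\setminus D$ contains a
cylinder.
\end{lemma}
\begin{proof}
Put $a=-(K_Y+D)\cdot H$, and choose a rational number $t$ such that $0<t<a/H^2$ and
$t^2H^2>9$. Then $(K_Y+tH)\cdot H<0$, so that we can apply Lemma \ref{lemm-mmp} to
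the pair $(Y,0)$ and the divisor $tH$. The resulting surface is smooth. In case (2)
it would be $\Pro^2$, which contradicts $t^2H^2>9$. Hence, $Y$ is fibered over a
smooth projective curve, of genus $b$ say, and a general fiber $R\cong\Pro^1$
satisfies $tH\cdot R<2$. It suffices to prove that $D\cdot R\leq1$.

Suppose that $D\cdot R\geq2$. Then $D$ contains a curve $\Gamma$ with
$\Gamma\cdot R\geq2$ that is either irreducible or a union of two sections. Its
arithmetic genus is at least $b$ in the first case, and at least $2b-1$ in the
second. By Serre duality, $H^2(Y,\cO(K_Y+\Gamma+2R))=0$, so that the Riemann--Roch
formula yields
$$h^0(Y,\cO(K_Y+\Gamma+2R))\geq p_a(\Gamma)-b+2(\Gamma\cdot R-1)>0.$$
Thus the class $K_Y+D+2R$ is effective, and $a\leq2H\cdot R<4/t$. This contradicts
$a>tH^2>9/t$.
\end{proof}

\subsection{The structure theorem}
\begin{theorem}\label{thm-cylinder}
Let $U$ be an admissible surface. If $\chi^t(U)<0$, then some radicial quotient of
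$U$ contains a cylinder.
\end{theorem}
\begin{proof}
Fix $\varepsilon>0$, and let $\mathcal{S}$ be the class of admissible surfaces that
satisfy $\chi^t\leq-\varepsilon$ and that have no radicial quotient containing a
cylinder. We assume that $\mathcal{S}$ is non-empty, and we derive a contradiction.

The class $\mathcal{S}$ is stable under radicial quotients. It is also stable under
the passage from $U$ to $U^\flat$ in Proposition \ref{prop-monotone}, because every
radicial quotient of $U^\flat$ is open in a radicial quotient of $U$. Thus, if
$(Y,D)$ is a model of a member of $\mathcal{S}$ and $(Y,D)\to(Z,B)$ is a
contraction sequence, then $\chi^t(Z\setminus B)\leq-\varepsilon$, and any surface
$U'$ obtained by applying Proposition \ref{prop-quotient} to $(Z,B)$ and $U^\flat$
belongs to $\mathcal{S}$. As before, we write $M=K_Z+B$.

\smallskip
\emph{Step 1: some model of a member of $\mathcal{S}$ has a test divisor.} Suppose
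not. Take a model of a member of $\mathcal{S}$, and a contraction sequence such that
$M$ is nef. We put $v=M^2$.

Assume that $v=0$. Let $H=M+tH_0$, with $H_0$ ample on $Z$ and $t>0$ rational. Then
$M\cdot H=tM\cdot H_0$, whereas
$$(M^2-4\chi^t(Z\setminus B))H^2\geq4\varepsilon\,(2tM\cdot H_0+t^2H_0^2).$$
For small $t$, condition \eqref{eq-hyp} holds and $s>3M\cdot H$. Proposition
\ref{prop-quotient} then provides a test divisor, contrary to our assumption.

Hence, $v>0$, and we can take $H=M$. Condition \eqref{eq-hyp} holds, with
$s^2\geq v^2+4\varepsilon v$. Let $(Y',D')$ and $H'$ be as in Proposition
\ref{prop-quotient}. Since $H'$ is not a test divisor, we have $s\leq3v$, so that
\begin{equation}\label{eq-lower}
v\geq\varepsilon/2.
\end{equation}
Choose a contraction sequence $(Y',D')\to(Z',B')$ such that $K_{Z'}+B'$ is nef. Let
$M'$ be the pullback of this divisor to $Y'$, and put $v'=(M')^2$. Then
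$$0\leq M'\cdot H'\leq(K_{Y'}+D')\cdot H'<v/p,\qquad (H')^2=v/p.$$
The Hodge index theorem implies that $v'<v/p$. We can repeat the argument with
$(Z',B')$ in the place of $(Z,B)$. After finitely many repetitions, we reach a
contradiction with \eqref{eq-lower}.

\smallskip
\emph{Step 2: the weights of these test divisors are unbounded.} Let $H_0$ be a test
divisor on a model $(Y,D)$ of a member of $\mathcal{S}$, and put
$$t=-\frac34\cdot\frac{(K_Y+D)\cdot H_0}{H_0^2}.$$
Then $(K_Y+D+tH_0)\cdot H_0<0$, so that Lemma \ref{lemm-mmp} applies to $tH_0$. Case
(1) of that lemma is excluded, because $Z\setminus B$ is open in a member of
$\mathcal{S}$. Hence, $-M$ is ample, and
$$M^2>t^2H_0^2=\frac{9}{16}\,w(H_0).$$
Condition \eqref{eq-hyp} holds for $H=-M$. Proposition \ref{prop-quotient} yields a
model $(Y',D')$ of a member of $\mathcal{S}$ and a nef divisor $H'$ such that
$(K_{Y'}+D')\cdot H'<-M^2$ and $(H')^2=M^2/p$. This is a test divisor, and
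$$w(H')>pM^2>\frac98\,w(H_0).$$

By iteration, we obtain a test divisor of weight greater than $9$. By Lemma
\ref{lemm-nine}, some member of $\mathcal{S}$ contains a cylinder, which is the
desired contradiction.
\end{proof}

\subsection{Affine surfaces}
\begin{cor}\label{cor-affine}
Let $U$ be a normal affine surface such that $\chi(U)<0$. There exist a radicial
quotient $U\to U'$ and a surjective morphism $U'\to C$ with general fiber $\A^1$,
where $C$ is a smooth curve with $\chi(C)\leq\chi(U)$.
\end{cor}
\begin{proof}
Since $\chi^t(U)\leq\chi(U)$, Theorem \ref{thm-cylinder} provides a quotient $U'$
that contains a cylinder. Choose a model $(Y,D)$ of $U'$ such that $D$ is disjoint
from the cylinder and the projection of the cylinder extends to a
$\Pro^1$-fibration $\varphi:Y\to\overline{C}$. The complement of the cylinder in $Y$
has a single horizontal component $S$, which is a section. A general fiber meets
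$D_\infty$, so that $S\subset D_\infty$. The divisors $D_x$ are therefore vertical,
and $\varphi$ induces a morphism $U'\to\overline{C}$. Let $C$ be its image.

Every fiber $F$ of $\varphi$ is supported on a tree of smooth rational curves. The
set $F\cap D_\infty$ is connected, because $D_\infty$ is connected and $S$ is its
only horizontal component. A connected union of $j$ components of $F$ has Euler
characteristic $j+1$. It follows that the Euler characteristic of the corresponding
fiber of $U'$ is the number of components of $F$ that are not contained in $D$. This
number is at least one over every point of $C$. Since $U'\to C$ is a trivial
$\A^1$-bundle over a dense open subset, we find $\chi(U)=\chi(U')\geq\chi(C)$.
\end{proof}

\section{The Bogomolov bound}\label{sec-bound}
\subsection{Log terminal surfaces of Picard number one}
\begin{prop}\label{prop-ruled}
Let $X$ be a projective klt surface of Picard number one. If a radicial quotient
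$X'$ of $X$ contains a cylinder, then $\chi^t(X)>0$.
\end{prop}
\begin{proof}
Choose a resolution $Y\to X'$ that is an isomorphism over the cylinder, and such that
the projection extends to a $\Pro^1$-fibration $Y\to\overline{C}$. The complement of
the cylinder has a single horizontal component, which is a section. This section is
contracted to a point $x'$ of $X'$; otherwise, a general fiber would give a curve of
self-intersection zero on $X'$.

Let $Y\to Z\to X'\times\overline{C}$ be the Stein factorization, and let $S$ be the
image of the section in $Z$. The morphism $Y\to Z$ contracts precisely the vertical
exceptional curves of $Y\to X'$. Hence, $Z$ has rational singularities, it is
$\Q$-factorial of Picard number two, and $Z\setminus S\cong X'\setminus\{x'\}$. In
particular, all the fibers of $Z\to\overline{C}$ are irreducible, and $S$ is a
section of this morphism.

We first show that $\chi^t(S)>0$. Let $\widetilde{Z}$ be the normalization of $Z$ in
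$k(X)$. It is $\Q$-factorial, since $Z$ is a radicial quotient of it. The morphism
$\widetilde{Z}\to X$ is birational, and its exceptional locus is the irreducible
curve $\widetilde{S}$ lying over $S$. Because $X$ is klt,
$K_{\widetilde{Z}}+\widetilde{S}$ is the sum of the pullback of $K_X$ and a positive
multiple of $\widetilde{S}$. Thus
$(K_{\widetilde{Z}}+\widetilde{S})\cdot\widetilde{S}<0$, and Lemma \ref{lemm-curve}
gives $\chi^t(S)=\chi^t(\widetilde{S})>0$.

Now let $mF$ be a fiber of $Z\to\overline{C}$, with $F$ reduced, and let $z$ be the
point where it meets $S$. We claim that
\begin{equation}\label{eq-fiber}
\chi^t(F\setminus S)\geq1/r(z).
\end{equation}
Let $m'$ be the prime-to-$p$ part of $m$, and let $\tau$ be a local parameter on
$\overline{C}$ at the image of $z$. Adjoining an $m'$-th root of $\tau$ and
normalizing, we obtain a cyclic \'etale cover of the punctured spectrum of
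$\widehat{\cO}_{Z,z}$. This cover is connected, because $\tau$ restricts to a local
parameter on $S$. Hence, $r(z)\geq m'$.

We have $(K_Z+S+F)\cdot F=-1/m$. By Lemma \ref{lemm-curve}, the curve $F\setminus S$
is an affine line that contains at most one singular point of $Z$. If there is none,
\eqref{eq-fiber} is clear. If there is one, say $y$, then $(Z,F)$ is plt at $y$.
Since $mF$ is Cartier, (F2) implies that $n(y)$ divides $m$. By Lemma
\ref{lemm-divides}, $r(y)$ divides $m'$, so that
$\chi^t(F\setminus S)=1/r(y)\geq1/r(z)$. This proves the claim.

Over a dense open subset of $\overline{C}$, the surface $Z$ is smooth and
$Z\setminus S$ is a trivial $\A^1$-bundle. Applying \eqref{eq-fiber} to the
remaining fibers, we conclude that
$$\chi^t(X)=\chi^t(X')\geq\chi^t(Z\setminus S)\geq\chi^t(S)>0.$$
\end{proof}

\begin{theorem}[Bogomolov bound]\label{thm-bound}
If $X$ is a projective klt surface of Picard number one over $k$, then
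$$\sum_{x\in X}\Bigl(1-\frac{1}{r(x)}\Bigr)\leq\chi(X).$$
\end{theorem}
\begin{proof}
The surface $X$ is admissible, by (F1). If $\chi^t(X)$ were negative, Theorem
\ref{thm-cylinder} and Proposition \ref{prop-ruled} would imply that it is positive.
\end{proof}

\subsection{Rational homology projective planes}
A normal projective surface is a \emph{rational homology projective plane} if it has
the same $\ell$-adic Betti numbers as $\Pro^2$. Such a surface has Picard number one
and Euler characteristic $3$. A point $x$ is a \emph{tame quotient singularity} if
its completed local ring is the ring of invariants of $k[[u_1,u_2]]$ under a finite
subgroup $G_x$ of $\mathrm{GL}_2(k)$ of order prime to $p$. We can assume that $G_x$
contains no pseudo-reflections. Then $x$ is klt, and $r(x)=|G_x|$.

\begin{cor}\label{cor-five}
Let $X$ be a rational homology projective plane over $k$ with only tame quotient
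singularities. Then
$$\sum_{x\in X}\Bigl(1-\frac{1}{|G_x|}\Bigr)\leq3,$$
and $X$ has at most five singular points.
\end{cor}
\begin{proof}
The inequality is a special case of Theorem \ref{thm-bound}. If $X$ has more than
five singular points, then it has exactly six, and all the groups $G_x$ at these
points have order two. We exclude this case by the usual argument with binary codes.

Here $p$ is odd, and the minimal resolution $Y$ contains six disjoint $(-2)$-curves
$E_1,\ldots,E_6$. Both its Picard number and its second Betti number are equal to
$7$. By the Kummer sequence, the injection
$\mathrm{NS}(Y)\otimes\Z_2\to H^2(Y,\Z_2(1))$ has torsion-free cokernel, so that it
is an isomorphism. Let $\Lambda$ be the quotient of $\mathrm{NS}(Y)$ by its torsion.
By Poincar\'e duality, the intersection form on $\Lambda/2\Lambda$ is
non-degenerate. The classes of the $E_i$ span a totally isotropic subspace, of
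dimension at most $3$. Hence, the kernel of the corresponding map
$\F_2^6\to\Lambda/2\Lambda$ contains a subspace $V$ of dimension $3$.

If a non-zero element of $V$ has support $J$, then $\sum_{i\in J}E_i=2L$ for some
$L\in\Lambda$. We have $K_Y\cdot L=0$, so that $L^2=-|J|/2$ is even, and $|J|=4$. The
supports of the seven non-zero elements of $V$ thus have total size $28$. But each of
the six coordinates is non-zero on at most four elements of $V$, a contradiction.
\end{proof}

Both assertions are optimal for all sufficiently large $p$. Indeed, there is a
complex rational homology projective plane with singularities $3A_1+2A_3$ \cite{hk},
and it can be specialized to every sufficiently large characteristic.

\subsection{Some counterexamples}\label{subsec-counter}
The following examples indicate the limits of our results.
\begin{enumerate}
\item One cannot replace $r(x)$ by $n(x)$ in Theorem \ref{thm-bound}, for any $p$.
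Let $q$ be a power of $p$, and put $\nu=q^2+q+1$. Blow up the $\F_q$-points of
$\Pro^2$, and contract the strict transforms of the $\F_q$-lines, which are disjoint
curves of self-intersection $-q$ (see \cite{langer,ct}). The result is a klt rational
homology projective plane $X$ with $\nu$ singular points. They satisfy $n(x)=q$ and
$r(x)=1$, and $\nu(1-1/q)>3$.

\item In the same example, $K_X$ is ample for $q\geq4$, and
$K_X^2=9-\nu+\nu(q-2)^2/q$ is unbounded, whereas $\chi^t(X)=3$. Thus $K_X^2$ cannot
be bounded in terms of $p$ and $\chi^t(X)$.

\item Theorem \ref{thm-bound} fails without the klt condition. The projective cone
over a smooth curve of genus $g\geq2$ has $\chi^t=2-2g$.

\item Theorem \ref{thm-cylinder} fails for surfaces that are not admissible. Let
$a,b\geq2$ be coprime integers that are prime to $p$. The weighted blow-up of a point
on an abelian surface, with weights $(a,b)$, has $\chi^t=1/a+1/b-1<0$, and it is not
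covered by rational curves.

\item The radicial quotient in Theorem \ref{thm-cylinder} is needed. Let $m>1$ be
prime to $p$, put $\theta=y^m-x^p$, and let $U\subset\A^2$ be the locus where
$\theta\notin\{0,1\}$. Then $(\theta,y)$ defines a radicial quotient
$U\to(\A^1\setminus\{0,1\})\times\A^1$, so that $\chi(U)=-1$. The function $\theta$ is
constant on every affine line in $U$, and the smooth locus of each of its fibers is
$\mathbb{G}_m$. Hence, $U$ contains no cylinder.
\end{enumerate}

The singular points in the first example have no non-trivial \'etale covers of their
punctured spectra at all. Our argument does not detect wildly ramified covers, and it
leaves the following question open.

\begin{question}
Does Theorem \ref{thm-bound} remain true if $r(x)$ is replaced by the order of the
full local \'etale fundamental group at $x$?
\end{question}

\end{document}
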